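\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Conjecture}{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{claim}[lem]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}

\title{Counting mod $p$ Galois representations of level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a prime $p$, Chandrashekhar Khare asked about the growth of the number $R(p)$ of odd irreducible representations $\Gal(\overline\Q/\Q)\to\GL_2(\overline\F_p)$ that are unramified outside $p$. This number is known to lie between constant multiples of $p^2$ and $p^3$. We show that $R(p)=p^{3-o(1)}$ for almost all primes, and that $R(p)\ge p^{5/2-o(1)}$ for all primes.
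\end{abstract}

\maketitle

\section{Introduction}

Given a prime $p$, let $R(p)$ be the number of isomorphism classes of continuous, odd, irreducible representations
$$\rho:\Gal(\overline\Q/\Q)\to\GL_2(\overline\F_p)$$
that are unramified outside $p$. By Khare's proof of Serre's conjecture in level one \cite{Kh06} and by \cite[Theorem 3.4]{Ed92}, each such $\rho$ is a cyclotomic twist of the representation attached to a cuspidal eigenform of level one and weight at most $p+1$. Counting eigenforms and twists gives
\begin{equation}\label{upper}
R(p)\le \frac{p^3}{48}+O(p^2).
\end{equation}
Congruent eigenforms give the same representation, so a lower bound for $R(p)$ requires some control of the congruences modulo $p$ between eigenforms. The question of the true growth of $R(p)$ was raised by Khare \cite{Kh07}. The computations of Centeleghe \cite{Ce11} and of Citro and Ghitza \cite{CG13} support the following answer.

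\begin{Conjecture}\label{conj}
$R(p)\sim p^3/48$ as $p\to\infty$.
\end{Conjecture}

Serre proved that $R(p)\gg p^2$ for large $p$ (see \cite{Kh07,Ce11}). This is the order of magnitude provided by one eigenform in each weight together with its twists. We know of no earlier improvement of the exponent $2$. Our main result raises it to $5/2$.

\begin{teo}\label{all}
There is a constant $c>0$ such that for every sufficiently large prime $p$,
$$R(p)\ge c\,\frac{p^{5/2}}{(\log p)^{9/4}}.$$
\end{teo}

Outside a set of primes of density zero, a simpler argument determines the exponent of growth.

\begin{teo}\label{almost}
For every $\epsilon>0$, the set of primes $p$ such that
$$R(p)\ge \frac{p^3}{(\log p)^{2+\epsilon}}$$
has natural density one. In particular, $\log R(p)/\log p\to 3$ along a set of primes of density one.
\end{teo}

The last assertion follows from the first one and (\ref{upper}). We do not prove Conjecture \ref{conj} itself, and we do not obtain the exponent $3$ for every prime.

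The method comes from the work of Boschheidgen and Jaikin-Zapirain on twisted $L^2$-Betti numbers \cite{BJ22}. They reduce a finite dimensional twist modulo a large prime. There it factors through a finite group and is absorbed by a permutation module. They then compare ranks in characteristic $p$ and in characteristic zero by an archimedean estimate \cite[Claims 3.4 and 3.5]{BJ22}. In our situation the twist is $\Sym^{k-2}$, where $k$ is the weight, and the finite group is $\GL_2(\F_p)$.

The resulting passage from weight $k$ and level one to weight two and level $p$ is classical (see \cite{AS86}). Discriminants of Hecke operators were used to count eigensystems numerically in \cite{Ce11}, and archimedean bounds for congruences between modular forms appear in \cite{Mu99,Ul00}.

We now describe the proofs. The number of representations coming from weight $k$ is at least the rank modulo $p$ of a matrix of the form $(\Tr(T_mT_n))_{m,n}$, where the $T_n$ are Hecke operators. This rank is large if the matrix has a lift whose determinant is nonzero and small. The obvious lift, given by the traces in weight $k$, has a very large determinant. However, it does not depend on $p$, and so only few primes can lower its rank substantially. This gives Theorem \ref{almost}.

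For an individual prime we lift to weight two and level $p$, with a character $\chi$, and let $m$ and $n$ run over primes $\ell\le X$. The new matrix $G_\chi$ is still too large, because its diagonal entries are close to $\frac{p}{12}(\ell+1)\chi(\ell)$. This contribution comes from the volume term of the trace formula, and it vanishes modulo $p$. Hence we may replace $G_\chi$ by
$$E_\chi=12\,G_\chi-p\cdot\diag\bigl((\ell+1)\chi(\ell)\bigr).$$
On average over $\chi$ the rows of $E_\chi$ have length about $X^2$, which allows us to take $X$ close to $\sqrt p$. It remains to see that the matrix is still nonsingular after its main term has been removed. This follows from the denominator of the volume term: if we use only primes $\ell\equiv1\pmod 3$, then $E_\chi$ is diagonal and invertible modulo $3$.

\section{Preliminaries}

\subsection{General notation}

Throughout, $p\ge5$ is a prime, and all weights $k$ are even. The constants implied by $\ll$, $\asymp$ and $O(\cdot)$ are absolute. We write $\sigma(n)$ for the sum of the positive divisors of $n$.

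We regard $\overline\Q$ as a subfield of $\CC$. For each $p$ we fix a maximal ideal $\pp$ above $p$ in the ring of algebraic integers, and we identify its residue field with $\overline\F_p$. If the entries of a matrix $A$ are algebraic integers, then $\rk_p(A)$ denotes the rank of its reduction modulo $\pp$.

Let $\tau$ be the Dirichlet character modulo $p$ such that $\tau(x)\equiv x\pmod\pp$ for all $x$. The even characters modulo $p$ are the characters $\tau^{k-2}$ with $2\le k\le p-1$.

\subsection{Eigenforms and Galois representations}

Let $S_k$ be the space of cusp forms of weight $k$ for $\SL_2(\Z)$, and put $d_k=\dim S_k$. Then $k/12-2\le d_k\le k/12$, and a form $f=\sum_{n\ge1} a_n(f)q^n$ in $S_k$ is determined by $a_1(f),\ldots,a_{d_k}(f)$. The normalized eigenforms form a basis of $S_k$. Their coefficients are algebraic integers, and $T_nf=a_n(f)f$. Since $n$ has at most $2\sqrt n$ divisors, Deligne's bound \cite{De74} gives
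\begin{equation}\label{deligne}
|a_n(f)|\le 2n^{k/2}.
\end{equation}

To a normalized eigenform $f\in S_k$ is attached an odd semisimple representation $\rho_f:\Gal(\overline\Q/\Q)\to\GL_2(\overline\F_p)$, unramified outside $p$. For a prime $\ell\ne p$, the characteristic polynomial of a Frobenius element at $\ell$ is the reduction of $x^2-a_\ell(f)x+\ell^{k-1}$. Thus $\rho_f$ determines $a_n(f)$ modulo $\pp$ for every $n$ prime to $p$. We denote by $r_k(p)$ the number of isomorphism classes of the representations $\rho_f$ with $f\in S_k$. Clearly $r_k(p)\le d_k$.

For a finite set $\mathcal N$ of positive integers we put
$$G_k(\mathcal N)=\bigl(\Tr(T_mT_n\mid S_k)\bigr)_{m,n\in\mathcal N}=\Bigl(\sum_f a_m(f)a_n(f)\Bigr)_{m,n\in\mathcal N},$$
where $f$ runs over the normalized eigenforms. This is a matrix over $\Z$. Modulo $\pp$ its rows lie in the span of the vectors $(a_n(f))_{n\in\mathcal N}$. Therefore, if the elements of $\mathcal N$ are prime to $p$,
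\begin{equation}\label{rankcount}
\rk_p(G_k(\mathcal N))\le r_k(p).
\end{equation}

Let $\omega$ be the cyclotomic character modulo $p$, and let $\omega_2$ be a fundamental character of level two of an inertia group $I_p$ at $p$. Thus $\omega_2$ has order $p^2-1$, and $\omega_2^{p+1}=\omega|_{I_p}$. The following result is due to Deligne and Fontaine.

\begin{teo}\cite[Theorems 2.5 and 2.6]{Ed92}\label{inertia}
Let $f\in S_k$ be a normalized eigenform with $k\le p+1$. Then the semisimplification of $\rho_f|_{I_p}$ is $\omega^{k-1}\oplus1$ or $\omega_2^{k-1}\oplus\omega_2^{p(k-1)}$.
\end{teo}

We use it through the following standard consequence.

\begin{lem}\label{twists}
We have
$$R(p)\ge\frac{p-1}{2}\sum_{4\le k\le p-1}(r_k(p)-1).$$
Moreover, if $K<p/2$, then $R(p)\ge(p-1)\sum_{4\le k\le K}(r_k(p)-1)$.
\end{lem}

\begin{proof}
Let $4\le k\le p-1$. Since $p+1$ does not divide $k-1$, the character $\omega_2^{k-1}$ is not a power of $\omega|_{I_p}$. By the Kronecker--Weber theorem, a reducible $\rho_f$ is a sum of two powers of $\omega$, and so it equals $\omega^{k-1}\oplus1$ by Theorem \ref{inertia}. Hence weight $k$ provides at least $r_k(p)-1$ irreducible representations.

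Consider the triples $(k,i,\rho)$ such that $4\le k\le p-1$, $i\in\Z/(p-1)\Z$, and $\rho$ is the class of an irreducible $\rho_f$ with $f\in S_k$. Each triple gives a representation $\rho'=\rho\otimes\omega^i$ counted by $R(p)$. It also gives an ordering of the two inertial characters of $\rho'$, namely
$$(\omega^{i+k-1},\ \omega^i)\quad\text{or}\quad(\omega^i\omega_2^{k-1},\ \omega^i\omega_2^{p(k-1)}).$$
Which of the two cases occurs depends only on $\rho'$. The quotient of the first character by the second determines $k-1$ modulo $p-1$ in the first case, and modulo $p+1$ in the second. So $\rho'$ and the ordering determine $k$, then $i$, and then $\rho$.

It follows that each $\rho'$ comes from at most two triples. If there are two, with weights $k$ and $k'$, then $k+k'-2$ is divisible by $p-1$ or by $p+1$. This is impossible when $k,k'<p/2$.
\end{proof}

\subsection{The trace formula}

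For an even character $\chi$ modulo $p$, let $S_2(p,\chi)$ be the space of cusp forms of weight two, level $p$ and character $\chi$. We put
$$\Tr_k(n)=\Tr(T_n\mid S_k)\quad\text{and}\quad\Tr_\chi(n)=\Tr(T_n\mid S_2(p,\chi)).$$
These numbers are algebraic integers, as they are sums of Hecke eigenvalues. If $\ell$ and $\ell'$ are distinct primes different from $p$, then $T_\ell T_{\ell'}=T_{\ell\ell'}$ on both spaces, and
\begin{equation}\label{hecke}
T_\ell^2=T_{\ell^2}+\ell^{k-1}T_1\ \text{ on }S_k,\qquad T_\ell^2=T_{\ell^2}+\ell\chi(\ell)T_1\ \text{ on }S_2(p,\chi).
\end{equation}

Let $H(D)$ be the Hurwitz class number of discriminant $-D<0$. If $x^2-tx+n=(x-\alpha)(x-\beta)$, we put
$$P_k(t,n)=\sum_{j=0}^{k-2}\alpha^j\beta^{k-2-j}\in\Z[t,n]
\quad\text{and}\quad
Q_\chi(t,n)=\sum_{\substack{x\in\F_p\\ x^2-tx+n=0}}\chi(x).$$
In the second sum a double root is counted once. We need two cases of the Eichler--Selberg trace formula (see \cite[Theorem 2.2]{SV91}).

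\begin{teo}\label{trace}
For $k\ge2$ and $n\ge1$,
\begin{multline}\label{tracek}
\Tr_k(n)=\frac{k-1}{12}(\sqrt n)^{k-2}-\frac12\sum_{t^2<4n}H(4n-t^2)P_k(t,n)\\
-\frac12\sum_{ab=n}\min(a,b)^{k-1}+\delta_{k,2}\,\sigma(n).
\end{multline}
If $\chi$ is an even character modulo $p$, $p\nmid n$ and $4n<p^2$, then
\begin{multline}\label{tracechi}
\Tr_\chi(n)=\frac{p+1}{12}\chi(\sqrt n)-\frac12\sum_{t^2<4n}H(4n-t^2)Q_\chi(t,n)\\
-\sum_{ab=n}\min(a,b)\chi(a)+\delta_{\chi,1}\,\sigma(n).
\end{multline}
In both formulas the first term is omitted if $n$ is not a square, $t$ runs over integers, $a$ and $b$ run over positive integers, and $\delta$ is the Kronecker delta.
\end{teo}

The condition $4n<p^2$ ensures that no order of conductor divisible by $p$ occurs in the general formula. Since $S_2=0$, the case $k=2$ of (\ref{tracek}) shows that
\begin{equation}\label{sumH}
\sum_{t^2<4n}H(4n-t^2)\le2\sigma(n).
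\end{equation}
By Dirichlet's class number formula, the order of discriminant $-d$ has class number $O(\sqrt d\log d)$. Summing over the discriminants $-d=-D/f^2$, we obtain
\begin{equation}\label{maxH}
H(D)\ll\sqrt D\,(\log D)^2\qquad(D\ge3).
\end{equation}

\section{The proofs of the main results}

We begin with weights that are small compared with $p$, where no change of level is needed. This case gives Theorem \ref{almost}. The second subsection treats all weights at once and proves Theorem \ref{all}.

\subsection{The case of small weights}

We will deduce Theorem \ref{almost} from a more precise statement.

\begin{teo}\label{small}
Let $0<\eta<1$, and let $K$ be sufficiently large in terms of $\eta$. Then
$$R(p)\ge(1-\eta)\frac{pK^2}{48}$$
for all primes $p$, with at most $6K/\eta$ exceptions.
\end{teo}

The next lemma is the comparison of ranks used in both subsections. It plays the role of \cite[Claim 3.5]{BJ22}.

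\begin{lem}\label{compare}
Let $L$ be a number field in which $p$ is unramified, and let $A=(a_{ij})\in\Mat_s(\OO_L)$ be a matrix whose determinant is a nonzero rational integer. Then $p^{\,s-\rk_p(A)}$ divides $\det A$. In particular, if $B>0$ and $\sum_{i,j}|a_{ij}|^2\le sB^2$, then
$$\rk_p(A)\ge s\Bigl(1-\frac{\log B}{\log p}\Bigr).$$
\end{lem}

\begin{proof}
The localization of $\OO_L$ at $\pp\cap\OO_L$ is a discrete valuation ring with uniformizer $p$. In the Smith normal form of $A$ over this ring, exactly $s-\rk_p(A)$ diagonal entries are divisible by $p$. This proves the first assertion.

The inequality between the arithmetic and geometric means, applied to the eigenvalues of $AA^*$, gives $|\det A|\le B^s$. Hence $p^{\,s-\rk_p(A)}\le B^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
We first fix the weight and let the prime vary.

\begin{claim}\label{defect}
For every $k\ge4$ we have $\displaystyle\sum_{p>k}(d_k-r_k(p))\le k^2/12$.
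\end{claim}

\begin{proof}
We may assume that $d=d_k\ge1$. Let $f_1,\ldots,f_d$ be the normalized eigenforms of $S_k$, and put $M=(a_n(f_i))_{1\le i,n\le d}$. The matrix $M$ is invertible, since a form in $S_k$ is determined by its first $d$ coefficients. Hence $G=G_k(\{1,\ldots,d\})=M^TM$ has nonzero determinant. Hadamard's inequality for the columns of $M$, together with (\ref{deligne}) and $d\le k/12$, gives
$$|\det G|\le\prod_{n=1}^d 4dn^k\le(4d^{k+1})^d\le k^{kd}\le k^{k^2/12}.$$
If $p>k$, then $1,\ldots,d$ are prime to $p$. So $p^{\,d-r_k(p)}$ divides $\det G$, by (\ref{rankcount}) and Lemma \ref{compare}. The product of these prime powers is therefore at most $k^{k^2/12}$, and the claim follows.
\end{proof}

Put $\Delta(p)=\sum_{4\le k\le K}(d_k-r_k(p))\ge0$. By Claim \ref{defect},
$$\sum_{p>K}\Delta(p)\le K^3/24.$$
Thus at most $4K/\eta$ primes $p>K$ satisfy $\Delta(p)>\eta K^2/96$. We discard them, and also the primes $p\le2K$. Since $\sum_{4\le k\le K}d_k=K^2/48+O(K)$, Lemma \ref{twists} shows that every remaining prime satisfies
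$$R(p)\ge(p-1)\Bigl(\Bigl(1-\frac\eta2\Bigr)\frac{K^2}{48}-O(K)\Bigr).$$
For large $K$ this is at least $(1-\eta)pK^2/48$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
Let $P$ be large. We apply Theorem \ref{small} with $\eta=1/2$ and $K=10P/(\log P)^{1+\epsilon/2}$. Apart from at most $12K=o(P/\log P)$ exceptions, the primes $p\le P$ satisfy
$$R(p)\ge \frac{pK^2}{96}\ge\frac{pP^2}{(\log P)^{2+\epsilon}}.$$
The function $x^2/(\log x)^{2+\epsilon}$ is eventually increasing. So the right-hand side is at least $p^3/(\log p)^{2+\epsilon}$ once $p$ is large in terms of $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{all}}

Let $X$ be a real number with $7\le X<p/4$, to be chosen at the end. We put
$$\LL=\{\ell\le X:\ \ell\text{ is prime and }\ell\equiv1\ (\mathrm{mod}\ 3)\}\quad\text{and}\quad h=|\LL|.$$
By the prime number theorem for arithmetic progressions, $h\asymp X/\log X$. Formula (\ref{tracechi}) applies to $n=1$ and to $n=\ell\ell'$ for all $\ell,\ell'\in\LL$.

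For an even character $\chi$ modulo $p$ we define the $h\times h$ matrices
$$G_\chi=\bigl(\Tr(T_\ell T_{\ell'}\mid S_2(p,\chi))\bigr)_{\ell,\ell'\in\LL},\qquad
E_\chi=12\,G_\chi-p\cdot\diag\bigl((\ell+1)\chi(\ell)\bigr)_{\ell\in\LL}.$$
Let $L$ be the field generated by the $(p-1)$-th roots of unity. The prime $p$ is unramified in $L$. The entries of $G_\chi$ are algebraic integers, and they lie in $L$ by (\ref{hecke}) and (\ref{tracechi}). So $G_\chi$ and $E_\chi$ are matrices over $\OO_L$.

We first show that $E_\chi$ can replace the matrices of higher weight.

\begin{claim}\label{congruence}
Let $2\le k\le p-1$ and $\chi=\tau^{k-2}$. Then
$$\rk_p(E_\chi)\le r_k(p)+r_{p+3-k}(p).$$
\end{claim}

\begin{proof}
Put $k'=p+3-k$. We will check that if $p\nmid n$ and $4n<p^2$, then
\begin{equation}\label{cong}
\Tr_\chi(n)\equiv\Tr_k(n)+n^{k-2}\Tr_{k'}(n)\pmod\pp.
\end{equation}
This classical congruence reflects the fact that $\Sym^{k-2}$ and $\det^{k-2}\otimes\Sym^{k'-2}$ are the composition factors of a summand of the permutation module of $\GL_2(\F_p)$ on nonzero vectors. We compare the formulas of Theorem \ref{trace} term by term. All their denominators divide $12$, and so they are prime to $p$.

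For $\alpha\in\F_p^\times$ we have
\begin{equation}\label{double}
(k-1)\alpha^{k-2}+\alpha^{2k-4}(k'-1)\alpha^{k'-2}=(p+1)\alpha^{k-2}=\alpha^{k-2}.
\end{equation}
With $\alpha=\sqrt n$, this matches the first terms.

For the second terms we need
$$P_k(t,n)+n^{k-2}P_{k'}(t,n)\equiv Q_\chi(t,n)\pmod\pp.$$
Let $\alpha,\beta\in\F_{p^2}^\times$ be the roots of $x^2-tx+n$. If $\alpha=\beta$, the required congruence is (\ref{double}). Otherwise the left-hand side reduces to
$$\frac{\alpha^{k-1}-\beta^{k-1}+\alpha^p\beta^{k-2}-\beta^p\alpha^{k-2}}{\alpha-\beta}.$$
If $\alpha,\beta\in\F_p$, this equals $\alpha^{k-2}+\beta^{k-2}$. If not, then $\alpha^p=\beta$ and $\beta^p=\alpha$, and it equals $0$. In both cases we obtain the reduction of $Q_\chi(t,n)$.

For the third terms, let $n=ab$ and $u=\min(a,b)$. Then
$$u^{k-1}+n^{k-2}u^{k'-1}=u^{k-1}+u^p(n/u)^{k-2}\equiv u\,(a^{k-2}+b^{k-2})\pmod p,$$
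and we sum over the pairs $(a,b)$, using the symmetry between $a$ and $b$. The last terms agree because $k'\ne2$, and $\chi=1$ exactly when $k=2$. This proves (\ref{cong}).

For $\ell\in\LL$ we also have $\ell\chi(\ell)\equiv\ell^{k-1}\equiv\ell^{2k-4}\ell^{k'-1}\pmod\pp$. Hence (\ref{hecke}) and (\ref{cong}) give
$$G_\chi\equiv G_k(\LL)+U\,G_{k'}(\LL)\,U\pmod\pp,\qquad\text{where }U=\diag(\ell^{k-2})_{\ell\in\LL}.$$
Since $E_\chi\equiv12G_\chi\pmod\pp$, the claim follows from (\ref{rankcount}).
\end{proof}

The next claim is the reason for our choice of $\LL$.

\begin{claim}\label{nonzero}
For every even character $\chi$ modulo $p$, $\det E_\chi\ne0$.
\end{claim}

\begin{proof}
Since $G_\chi$ is a matrix over $\OO_L$,
$$\det E_\chi\equiv(-p)^h\prod_{\ell\in\LL}(\ell+1)\chi(\ell)\pmod{3\OO_L}.$$
The integers $p$ and $\ell+1$ are prime to $3$, and each $\chi(\ell)$ is a root of unity. Thus $\det E_\chi$ maps to a unit of the nonzero ring $\OO_L/3\OO_L$.
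\end{proof}

We now estimate the entries of $E_\chi$ on average.

\begin{claim}\label{size}
For all $\ell,\ell'\in\LL$,
$$\sum_{\chi\ne1}|(E_\chi)_{\ell,\ell'}|^2\ll pX^3(\log X)^2,$$
where $\chi$ runs over the nontrivial even characters modulo $p$.
\end{claim}

\begin{proof}For $\chi\ne1$ and $n=1$ or $n=\ell\ell'$, put
$$e_\chi(n)=\chi(\sqrt n)-6\sum_{t^2<4n}H(4n-t^2)Q_\chi(t,n)-12\sum_{ab=n}\min(a,b)\chi(a),$$
where $\chi(\sqrt n)$ is read as $0$ if $n$ is not a square. By (\ref{tracechi}),
$$12\Tr_\chi(n)=p\chi(\sqrt n)+e_\chi(n).$$
Together with (\ref{hecke}), this yields
\begin{equation}\label{entries}
(E_\chi)_{\ell,\ell'}=
\begin{cases}
e_\chi(\ell\ell')&\text{if }\ell\ne\ell',\\
e_\chi(\ell^2)+\ell\chi(\ell)e_\chi(1)&\text{if }\ell=\ell'.
\end{cases}
\end{equation}
From now on $n=\ell\ell'$. It has at most four divisors and satisfies $n\le X^2$. Moreover, $e_\chi(1)=O(1)$. Therefore, in both cases,
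\begin{equation}\label{fourier}
(E_\chi)_{\ell,\ell'}=-6\sum_{x\in\F_p^\times}w(x)\chi(x)+O(X),
\end{equation}
where
$$w(x)=\sum_{\substack{t^2<4n\\ t\equiv x+n/x\ (\mathrm{mod}\ p)}}H(4n-t^2).$$
The integers $t$ with $t^2<4n$ lie in an interval of length $4X<p$. So the sum defining $w(x)$ has at most one term, and (\ref{maxH}) gives
$$0\le w(x)\ll X(\log X)^2.$$
Each $t$ contributes to $w(x)$ for at most two values of $x$. Hence, by (\ref{sumH}),
$$\sum_x w(x)\le4\sigma(n)\ll X^2.$$
By the orthogonality relations, with $\psi$ running over all characters of $\F_p^\times$,
$$\sum_\psi\Bigl|\sum_x w(x)\psi(x)\Bigr|^2=(p-1)\sum_x w(x)^2\ll pX^3(\log X)^2.$$
The error term in (\ref{fourier}) contributes only $O(pX^2)$, and the claim follows.
\end{proof}

It remains to combine the three claims. Let $E$ be the block diagonal matrix whose blocks are the $E_\chi$, for the $(p-3)/2$ nontrivial even characters $\chi$. Its size is $s=h(p-3)/2$.

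By (\ref{entries}), an element $\gamma\in\Gal(L/\Q)$ sends $E_\chi$ to $E_{\gamma\circ\chi}$. Hence the algebraic integer $\det E$ lies in $\Z$. It is nonzero by Claim \ref{nonzero}. By Claim \ref{size}, the sum of the squared absolute values of the entries of $E$ is $O(h^2pX^3(\log X)^2)$. Since $h\ll X/\log X$, there is an absolute constant $C\ge1$ such that this sum is at most
$$s\cdot CX^4\log X.$$
We choose
$$X=\Bigl(\frac{p^2}{4C\log p}\Bigr)^{1/4}.$$
For large $p$ we have $7\le X<p/4$ and $CX^4\log X\le(p/2)^2$. Lemma \ref{compare}, applied with $B=p/2$, gives
$$\rk_p(E)\ge\frac{s\log2}{\log p}\gg\frac{pX}{(\log p)^2}\gg\frac{p^{3/2}}{(\log p)^{9/4}}.$$
The nontrivial even characters are the $\tau^{k-2}$ with $4\le k\le p-1$, and the map $k\mapsto p+3-k$ permutes these weights. So Claim \ref{congruence} implies that
$$\rk_p(E)\le2\sum_{4\le k\le p-1}r_k(p).$$
Finally, by Lemma \ref{twists}, for large $p$ we obtain
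$$R(p)\ge\frac{p-1}{4}\bigl(\rk_p(E)-p\bigr)\gg\frac{p^{5/2}}{(\log p)^{9/4}}.$$
This proves Theorem \ref{all}. \qed

\begin{rem}
The trivial character needs no averaging, because $E_1$ is already a matrix over $\Z$. This gives a result for a single weight. The computation leading to (\ref{entries}), now with the additional term $12\sigma(n)$ in $e_1(n)$, shows together with (\ref{sumH}) that the entries of $E_1$ are $O(X^2)$. For $X=p^{2/5}$ its rows have length $O(X^2\sqrt h)=o(p)$. By Claim \ref{nonzero}, we can apply Lemma \ref{compare} with $B=p/2$ when $p$ is large. Since $r_2(p)=0$, Claim \ref{congruence} then yields
$$r_{p+1}(p)\gg\frac{p^{2/5}}{(\log p)^2}.$$
\end{rem}

\end{document}
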